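\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remm}[thm]{Remark}
\newtheorem{deffo}[thm]{Definition}
\numberwithin{equation}{section}

\title[Localization without unique continuation]{Localization for non-stationary lattice Schr\"odinger operators without unique continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of Hurtado's theorem that a Schr\"odinger operator on $\ell^2(\Z^2)$ is localized at the bottom of the spectrum when its potential consists of independent, uniformly bounded variables with variances bounded below. The proof needs no unique continuation theorem, Sperner-type bound, Bernoulli decomposition or frozen sites. Instead we reveal the potential in shells around the defects of a box, and show that the dimension of a space of decaying solutions has a definite chance of dropping every three shells. This gives a Wegner estimate with stretched exponential probability, which is enough for the classical multiscale analysis. The argument is the same in every dimension.
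\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
We study the random Schr\"odinger operator
\[ H=-\Delta+V,\qquad [\Delta\psi](x)=\sum_{y\sim x}(\psi(y)-\psi(x)), \]
on $\ell^2(\Z^d)$, $d\ge1$, where $y\sim x$ means that $x$ and $y$ are nearest neighbors. Throughout, there are constants $M,\sigma>0$ such that:
\begin{enumerate}[label=(\Roman*)]
\item\label{ind} the variables $V_x$, $x\in\Z^d$, are independent;
\item\label{bdd} $0\le V_x\le M$ almost surely for every $x$;
\item\label{var} $\var V_x\ge\sigma^2$ for every $x$.
\end{enumerate}
The laws may be singular and may change from site to site. For $d=2$, Hurtado \cite{Hur24} proved that $H$ is localized near energy $0$ in the following two senses. Our purpose is to give a simpler proof.

\begin{deffo}
$H$ is Anderson localized in an interval $I$ if its spectrum in $I$ is pure point and every eigenfunction with eigenvalue in $I$ decays exponentially.
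\end{deffo}

\begin{deffo}
Let $\langle X\rangle$ be multiplication by $(1+|x|^2)^{1/2}$. We call $H$ strongly dynamically localized of order $(s_1,s_2)$ in $I$ if
\[ \E\Big[\sup_{t\in\R}\big\|\langle X\rangle^{s_1}e^{-itH}\chi_I(H)\delta_0\big\|^{s_2}\Big]<\infty. \]
\end{deffo}

\begin{thm}\label{main}
Assume \ref{ind}, \ref{bdd} and \ref{var}. There is $E_0>0$, depending only on $d$, $M$ and $\sigma$, such that:
\begin{enumerate}[label=(\Alph*)]
\item $H$ is almost surely Anderson localized in $[0,E_0]$;
\item $H$ is strongly dynamically localized of order $(s_1,s_2)$ in $[0,E_0]$ for all $s_1,s_2>0$.
\end{enumerate}
\end{thm}

The same argument gives resolvent bounds in finite volume. Let $|x|$ be the sup norm on $\Z^d$. An \emph{$L$-box} is a product of $d$ integer intervals, each having between $L$ and $2L$ points. We write $H_\Lambda=P_\Lambda HP_\Lambda$ for the truncation of $H$ to $\ell^2(\Lambda)$, and we fix
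\[ \theta=\frac1{100d}. \]

\begin{thm}\label{resolvent}
Assume \ref{ind}, \ref{bdd} and \ref{var}. There are $E_0,m_*,L_*>0$, depending only on $d$, $M$ and $\sigma$, such that for every $E\in[0,E_0]$ and every $L$-box $\Lambda$ with $L\ge L_*$,
\[ \P\Big[|(H_\Lambda-E)^{-1}(x,y)|\le e^{L^{9/10}-m_*|x-y|}\text{ for all }x,y\in\Lambda\Big]\ge1-e^{-L^\theta}. \]
\end{thm}

For $d=2$ these results contain \cite[Theorems 1.4, 1.5 and 1.6]{Hur24}. There $s_2$ must be small, and the resolvent bound is $e^{L^{1-\ve}-\ve|x-y|}$ with probability $1-L^{-\gamma}$ for $\gamma<1/2$. That bound follows from Theorem \ref{resolvent} with $\ve=\min\{1/10,m_*/2\}$, for any of the usual norms on $\Z^2$. The unique continuation theorem of \cite{Hur24}, which is the main tool there, is neither used nor reproved here.

As in \cite{Hur24}, the hypotheses do not force the spectrum to meet $[0,E_0]$; a sufficient condition is given in Section 2 of that paper. A lower bound other than $0$ in \ref{bdd} only shifts the energy.

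\subsection{Background}
The multiscale analysis (MSA) of Fr\"ohlich and Spencer \cite{FS83}, simplified by von Dreifus and Klein \cite{vDK89}, derives localization from an initial scale estimate and a Wegner estimate. The latter says that a given energy is unlikely to be very close to the spectrum of a box. It is easy for regular laws and is the main difficulty for singular ones. In one dimension it can be obtained from transfer matrices \cite{CKM87}; see \cite{GK24} for non-stationary potentials.

In higher dimensions the established route is that of Bourgain and Kenig \cite{BK05}, who treated the continuum. A unique continuation principle shows that an eigenfunction is not too small at many sites, and Sperner's theorem turns this into a Wegner estimate. The probability obtained is only a small negative power of the scale, and the MSA has to keep track of which sites are frozen and which are still free. Ding and Smart \cite{DS20} carried this out on $\Z^2$, and Li and Zhang \cite{LZ22} on $\Z^3$. Recently Li, Liu and Zhang \cite{LLZ26} treated i.i.d.\ potentials in all dimensions by proving a new probabilistic unique continuation principle. The non-stationary results of Hurtado in two and three dimensions \cite{Hur24,Hur26} follow the same route. In \cite{Hur24} this also takes uniform Bernoulli decompositions and a Sperner-type bound for general product measures. Dynamical localization is then deduced from work of Rangamani and Zhu \cite{RZ23}.

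The work closest to ours is that of Imbrie \cite{Imb21}, on potentials taking a large number of values at large disorder, and of Liu, Shi and Zhang \cite{LSZ26}, on a hierarchical Bernoulli model. Both reveal the potential in successive annuli and use one influential site in each to reduce the number of resonant eigenvalues. We owe this general plan to them. In those papers the influence of the site is bounded below in absolute terms, by the so-called cone property, and the annuli grow geometrically. We compare each shell only with the next one. This lets all shells have the same thickness, so that there are polynomially many trials rather than logarithmically many. Counting drops of dimension along an exposure of the potential also appears, for exact vanishing of solutions, in the work of Ganguly and Nachmias \cite{GN26}.

\subsection{Strategy and organization of the paper}
Suppose that a box of size $L$ has few defects, meaning sites at which the resolvent bound of a much smaller scale $\ell$ fails. Cut the box into shells of thickness $\ell$ around the defects. A resonance produces a solution which decays away from the defects, and such a solution loses a large factor from each shell to the next. We need no lower bound on its size. However small it is on one shell, it is negligible by comparison on the next. So the effect of changing the potential at a site where the solution is near its maximum over a shell cannot be undone further out.

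Two things have to be arranged: the site must be located before the shell is revealed, and several decaying solutions may be present at once. We keep track of the dimension of a space of decaying solutions. One comparison argument, Claim \ref{compare}, then settles both points. It locates the site within a cube of side $2\ell$, which costs only a factor $(2\ell)^{-d}$ in the chance of success.

Section \ref{prelim} fixes notation. Section \ref{keysec} proves the key lemma, and Section \ref{wegnersec} deduces the Wegner estimate. The appendices contain no new ideas. They give in full the MSA, in the two-box form of \cite{vDK89}, and the derivation of Theorem \ref{main}. Apart from textbook facts, the only result we quote is Schnol's theorem on generalized eigenfunctions.

\section{Preliminaries}\label{prelim}
Constants $C$ and $c$ depend only on $d$, $M$ and $\sigma$, and a scale is \emph{large} if it exceeds such a constant. Scales are integers. We put $b=4d+M$, so that $0\le H_\Lambda\le b$. All finite volume events below are semialgebraic sets of potentials, and hence are measurable.

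Condition \ref{var} is used only as follows. For $v\in[0,M]$ we have
\[ \sigma^2\le\E(V_x-v)^2\le\sigma^2/4+M^2\,\P[|V_x-v|\ge\sigma/2], \]
and therefore
\begin{equation}\label{anti}
\P[|V_x-v|\ge\sigma/2]\ge\rho:=\frac{\sigma^2}{2M^2}.
\end{equation}

\begin{deffo}
An $L$-box $\Lambda$ is $(E,m)$-regular if $E\notin\spec H_\Lambda$ and
\[ |(H_\Lambda-E)^{-1}(x,y)|\le e^{L^{9/10}-m|x-y|}\quad\text{for all }x,y\in\Lambda. \]
Otherwise it is $(E,m)$-singular.
\end{deffo}

Now fix $E$, a rate $0<m\le1$ and a scale $\ell$. Let $\Lambda$ be either $\Z^d$ or an $L$-box with $L\ge\ell$, and write $A=H_\Lambda-E$. For $x\in\Lambda$, the set
\[ B_x=\{y\in\Lambda:|y-x|<\ell\} \]
is an $\ell$-box.

\begin{deffo}
A site $x\in\Lambda$ is good if the $\ell$-box $B_x$ is $(E,m)$-regular, and bad otherwise.
\end{deffo}

We use goodness only through the next inequality, in which
\[ \Gamma=e^{2\ell^{9/10}},\qquad\kappa=\Gamma e^{-m\ell}. \]

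\begin{lem}\label{local}
If $\ell$ is large and $x$ is good, then every function $\psi$ on $\Lambda$ satisfies
\[ |\psi(x)|\le\kappa\max_{|y-x|\le\ell}|\psi(y)|+\Gamma\max_{y\in B_x}|A\psi(y)|. \]
\end{lem}
\begin{proof}
With $G=(H_{B_x}-E)^{-1}$, the geometric resolvent identity reads
\[ \psi(x)=\sum_{u\in B_x}G(x,u)\Big(A\psi(u)+\sum_{v\in\Lambda\setminus B_x,\ v\sim u}\psi(v)\Big). \]
In the inner sum $|u-x|=\ell-1$ and $|v-x|=\ell$. Insert the bound on $G$ and use $2d(2\ell)^de^{\ell^{9/10}+1}\le\Gamma$.
\end{proof}

In Sections \ref{keysec} and \ref{wegnersec} and in Appendix \ref{detsec}, $L$ is large, $\Lambda$ is an $L$-box, and
\begin{equation}\label{standing}
\ell=\lfloor L^\theta\rfloor,\qquad n=\ell^{d+2},\qquad\ell^{-1/20}\le m\le1,\qquad0\le E\le1.
\end{equation}
Here $n$ is the number of bad sites that we tolerate. It follows that
\begin{equation}\label{sizes}
\log|\Lambda|\le C\log\ell,\qquad|\Lambda|\le\Gamma,\qquad\kappa\le\Gamma^{-10}.
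\end{equation}

\section{Dimension drop key lemma}\label{keysec}
Fix a non-empty deterministic set $Z\subset\Lambda$, which should be thought of as a guess for the set of bad sites. For $j\ge0$ put
\[ S_j=\{x\in\Lambda:j\ell\le\dist(x,Z)<(j+1)\ell\},\qquad I_j=S_0\cup\dots\cup S_j. \]
For a real function $\psi$ on $\Lambda$, let $[\psi]_j=\max_{S_j}|\psi|$, with $[\psi]_j=0$ if $S_j$ is empty. If $x\in S_j$ and $j\ge1$, then all sites within distance $\ell$ of $x$ lie in $S_{j-1}\cup S_j\cup S_{j+1}$. We call a shell $S_j$ good if all its sites are good.

\begin{deffo}
Let $j\ge1$. A real function $\psi$ on $\Lambda$ is $j$-decaying if
\[ A\psi=0\text{ on }I_j\qquad\text{and}\qquad[\psi]_j<[\psi]_{j-1}. \]
If $S_1,\dots,S_{j-1}$ are good, $\nu_j$ is the largest dimension of a subspace of $\R^\Lambda$ whose non-zero elements are all $j$-decaying. Otherwise $\nu_j=0$.
\end{deffo}

Both notions depend only on the potential on $I_j$. A $1$-decaying function cannot vanish identically on $S_0$, so $\nu_1\le|S_0|$. Moreover,
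\begin{equation}\label{nested}
\text{if $S_j$ is good and $\psi$ is $(j+1)$-decaying, then}\quad0<[\psi]_j\le\kappa[\psi]_{j-1}.
\end{equation}
Indeed, Lemma \ref{local} gives $[\psi]_j\le\kappa\max\{[\psi]_{j-1},[\psi]_j,[\psi]_{j+1}\}$, while $[\psi]_{j+1}<[\psi]_j$ and $\kappa<1$. In particular such a $\psi$ is also $j$-decaying. Hence
\begin{equation}\label{monotone}
|S_0|\ge\nu_1\ge\nu_2\ge\cdots.
\end{equation}

\begin{lem}\label{key}
Let $j\ge1$. For every potential on $I_j$ for which $\nu_j\ge1$,
\[ \P[\nu_{j+3}<\nu_j\,|\,V_{I_j}]\ge\rho(2\ell)^{-d}. \]
\end{lem}
\begin{proof}
Fix the potential on $I_j$. Call an extension $V\in[0,M]^\Lambda$ of it \emph{persistent} if $\nu_{j+3}=\nu_j$. If $V$ is persistent, then $S_1,\dots,S_{j+2}$ are good. By \eqref{nested}, every $(j+3)$-decaying $\psi$ is then $j$-decaying and satisfies
\begin{equation}\label{tail}
[\psi]_{j+3}<[\psi]_{j+2}\le\kappa[\psi]_{j+1}.
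\end{equation}
Say that $x\in S_{j+1}$ is \emph{$k$-visible} for $V$ if some $(j+3)$-decaying $\psi$ has
\[ |\psi(x)|\ge\Gamma^{-k}[\psi]_{j+1}. \]
Every persistent $V$ has a $0$-visible site. We first show that visibility passes from one persistent potential to any other.

\begin{claim}\label{compare}
Let $V$ and $V'$ be persistent, let $0\le k\le4$, and let $x$ be $k$-visible for $V$. Then some $y\in B_x$ is $(k+4)$-visible for $V'$ and satisfies $y=x$ or $V_y\ne V'_y$.
\end{claim}

Let $A$ and $A'$ be the two operators, and let $\psi$ witness the visibility of $x$. Let $U'$ be a space of dimension $\nu_j$ whose non-zero elements are $(j+3)$-decaying for $V'$. These elements are $j$-decaying, as is $\psi$; this notion is the same for $V$ and $V'$. There is $\psi'\in U'$ such that $\phi=\psi-\psi'$ satisfies
\begin{equation}\label{inward}
[\phi]_{j-1}\le[\phi]_j.
\end{equation}
Otherwise $\psi\notin U'$ and every non-zero element of $U'+\R\psi$ is $j$-decaying, which contradicts the maximality of $\nu_j$. Since $\psi$ itself violates \eqref{inward}, we have $\psi'\ne0$. Put
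\[ \alpha=[\psi]_{j+1}>0,\qquad\alpha'=[\psi']_{j+1}>0,\qquad\Phi=\max_{j-1\le i\le j+2}[\phi]_i, \]
so that $\alpha'\le\alpha+\Phi$. On $I_{j+3}$ we have the two equations
\begin{equation}\label{twoeq}
A'\phi=(V'-V)\psi,\qquad A\phi=(V'-V)\psi'.
\end{equation}
The function $(V'-V)\psi$ vanishes on $I_j$, so by \eqref{tail} it is bounded by $M\alpha$ on $I_{j+3}$. Lemma \ref{local} for $V'$ therefore gives $|\phi|\le\kappa\Phi+M\Gamma\alpha$ on $S_j\cup S_{j+1}$. By \eqref{inward} the same bound holds on $S_{j-1}$. On $S_{j+2}$, \eqref{tail} gives $|\phi|\le\kappa(\alpha+\alpha')\le\kappa\Phi+2\kappa\alpha$. Thus $\Phi\le\kappa\Phi+(M\Gamma+2\kappa)\alpha$. As $\Gamma$ is large,
\begin{equation}\label{close}
\Phi\le\Gamma^2\alpha\qquad\text{and}\qquad\alpha'\le\Gamma^2\alpha.
\end{equation}

Now let $y$ maximize $|\psi'(y)|$ among the sites of $B_x$ with $y=x$ or $V_y\ne V'_y$. Apply Lemma \ref{local} for $V$ at $x$, using the second equation in \eqref{twoeq}:
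\[ \Gamma^{-k}\alpha\le|\psi(x)|\le|\psi'(x)|+|\phi(x)|\le(1+M\Gamma)|\psi'(y)|+\kappa\Gamma^2\alpha. \]
Since $\kappa\Gamma^2\le\Gamma^{-8}\le\frac12\Gamma^{-k}$, this and \eqref{close} give
\[ |\psi'(y)|\ge\Gamma^{-k-2}\alpha\ge\Gamma^{-k-4}\alpha'. \]
The site $y$ is not in $I_j$, by its definition. It is not in $S_{j+2}$, because $|\psi'(y)|>\kappa\alpha'$. So $y\in S_{j+1}$, and the claim is proved.

\begin{claim}\label{flip}
Let $V$ and $V'$ be persistent and equal away from a site $x$ which is $4$-visible for $V$. Then $|V_x-V'_x|<\sigma/2$.
\end{claim}

By Claim \ref{compare}, $x$ is $8$-visible for $V'$. Let $\psi$ and $\psi'$ be witnesses for $V$ and $V'$, and define $\alpha$ and $\alpha'$ as before. Summing $\psi A'\psi'-\psi'A\psi=0$ over $I_{j+2}$ gives Green's identity
\[ (V'_x-V_x)\psi(x)\psi'(x)=\sum_{\substack{u\in S_{j+2},\ v\in S_{j+3}\\u\sim v}}\big(\psi(u)\psi'(v)-\psi'(u)\psi(v)\big). \]
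By \eqref{tail} we obtain $|V'_x-V_x|\,\Gamma^{-12}\alpha\alpha'\le4d|\Lambda|\kappa^2\alpha\alpha'$. So $|V'_x-V_x|\le4d\,\Gamma^{-7}<\sigma/2$ by \eqref{sizes}, which proves the claim.

To finish, let $p$ be the probability that $V$ is not persistent. Here and below, probabilities are conditional on $V_{I_j}$. If there is no persistent potential, then $p=1$. Otherwise fix one, and fix a site $x_*$ which is $0$-visible for it. For $y\in B_{x_*}\cap S_{j+1}$, let $\mathcal E_y$ be the event that $V$ is persistent and $y$ is $4$-visible for $V$. By Claim \ref{compare}, every persistent $V$ lies in some $\mathcal E_y$.

Fix $y$ and condition on the potential at all other sites. If some value of $V_y$ puts $V$ in $\mathcal E_y$, then by Claim \ref{flip} and \eqref{anti}, $V$ fails to be persistent with conditional probability at least $\rho$. Averaging gives $p\ge\rho\,\P[\mathcal E_y]$. Therefore
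\[ 1-p\le\sum_y\P[\mathcal E_y]\le(2\ell-1)^d\,\frac p\rho, \]
and so $p\ge\rho(2\ell)^{-d}$.
\end{proof}

\begin{remm}
The new value of $V_y$ may well create bad sites. In that case $\nu_{j+3}=0$ or the argument above applies, and either way $\nu$ drops. We can afford this convention because the guess $Z$ is fixed in advance, and the resulting bound is strong enough to be summed over all guesses. This is why no frozen sites are needed.
\end{remm}

\section{Wegner estimate}\label{wegnersec}
We keep the assumptions \eqref{standing}, and prove the following.

\begin{lem}\label{wegner}
For every fixed $E\in[0,1]$,
\[ \P\Big[\Lambda\text{ has at most $n$ bad sites and }\dist(E,\spec H_\Lambda)\le2e^{-\sqrt L}\Big]\le e^{-2\ell}. \]
\end{lem}

We need one deterministic fact, a crude form of the cone property used in \cite{Imb21,LSZ26}. A \emph{slice} of $\Lambda$ is a non-empty set of the form $\{x\in\Lambda:x_1=t\}$.

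\begin{lem}\label{slices}
If $Y\subset\Lambda$ meets at most $w$ slices and $2w+2\le L$, then every function $\psi$ on $\Lambda$ satisfies
\[ \|\psi\|_\infty\le b^{2w}\max\big\{\|\psi\|_{\ell^\infty(\Lambda\setminus Y)},\|A\psi\|_\infty\big\}. \]
\end{lem}
\begin{proof}
Suppose that $\|A\psi\|_\infty\le h$ and that $|\psi|\le h$ on two adjacent slices. Solving the formula for $A\psi(z)$ for the term $\psi(z\pm e_1)$ shows that $|\psi|\le bh$ on the next slice in either direction. Any $x\in\Lambda$ lies in a run of $2w+2$ consecutive slices, and this run contains two adjacent slices which miss $Y$. Starting from these, we reach $x$ in at most $2w$ steps.
\end{proof}

\begin{proof}[Proof of Lemma \ref{wegner}]
Let $T=n^2\ell^{2d+1}$ and $J=3T+1$. Fix a non-empty $Z\subset\Lambda$ with $|Z|\le n$, and use the notation of Section \ref{keysec}.

\begin{claim}\label{nonres}
If all bad sites lie in $Z$ and $\nu_J=0$, then $A$ is invertible and $\|A^{-1}\|<\frac12e^{\sqrt L}$.
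\end{claim}

Let $\psi$ be real with $A\psi=0$ on $I_J$, and let $\mu$ be the supremum of $|\psi|$ outside $I_{J-1}$. All shells but $S_0$ are good, so $\nu_J=0$ means that $\psi$ is not $J$-decaying. Thus $[\psi]_{J-1}\le[\psi]_J\le\mu$. Lemma \ref{local}, applied at each site outside $I_{J-1}$, gives $\mu\le\kappa\mu+\Gamma\|A\psi\|_\infty$. Hence $\mu\le2\Gamma\|A\psi\|_\infty$.

The set $I_J$ meets at most $w$ slices, where
\[ w=2n(J+1)\ell\le10\,\ell^{5d+8}\le10L^{13/100}. \]
By Lemma \ref{slices}, therefore,
\[ \|\psi\|_\infty\le2\Gamma b^{2w}\|A\psi\|_\infty\qquad\text{whenever }A\psi=0\text{ on }I_J. \]
So $A$ is invertible, and $|A^{-1}(x,y)|\le2\Gamma b^{2w}$ for all $x\in\Lambda$ and $y\notin I_J$. Since $A^{-1}$ is symmetric, each of its columns obeys this bound outside $I_J$. Lemma \ref{slices}, applied to a column, now bounds every entry of $A^{-1}$ by $2\Gamma b^{4w}$. Thus $\|A^{-1}\|\le2|\Lambda|\Gamma b^{4w}<\frac12e^{\sqrt L}$, which proves the claim.

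It remains to estimate $\P[\nu_J\ge1]$. Put $N=n(2\ell)^d$ and $q=\rho(2\ell)^{-d}$. By \eqref{monotone} the $\nu_j$ are non-increasing and at most $N$. So Lemma \ref{key} gives
\[ \E\nu_{j+3}\le\E\nu_j-q\,\P[\nu_j\ge1]\le(1-q/N)\,\E\nu_j. \]
Iterating $T$ times,
\[ \P[\nu_J\ge1]\le Ne^{-qT/N}=N\exp(-\rho4^{-d}n\ell). \]
By Claim \ref{nonres}, the event in the lemma forces $\nu_J\ge1$ for at least one of the sets $Z$, of which there are at most $|\Lambda|^n$. Its probability is therefore at most $|\Lambda|^nN\exp(-\rho4^{-d}n\ell)$. This is less than $e^{-2\ell}$, because $\log|\Lambda|\le C\log\ell$.
\end{proof}

\appendix
\section{Deterministic part of the MSA}\label{detsec}
We still assume \eqref{standing}, and we put $m'=m-3\ell^{-1/10}>0$.

\begin{lem}\label{det}
Suppose that
\begin{enumerate}[label=(\Alph*)]
\item $\Lambda$ has at most $n$ bad sites;
\item $\dist(E,\spec H_\Lambda)\ge e^{-\sqrt L}$.
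\end{enumerate}
Then $\Lambda$ is $(E,m')$-regular.
\end{lem}
\begin{proof}
Fix $y\in\Lambda$ and let $\phi=A^{-1}\delta_y$. Put $k=\lceil L^{3/4}\rceil$ and $R=k\ell$. Let $\Phi_i$ be the maximum of $|\phi(z)|$ over $|z-y|\ge iR$, or $0$ if there is no such $z$. The $\Phi_i$ are non-increasing and at most $e^{\sqrt L}$. Call $i\ge1$ \emph{clear} if no bad site $z$ has $iR\le|z-y|<(i+2)R$. All but at most $2n$ indices are clear.

Let $i$ be clear. Starting from a site $z$ with $|z-y|\in\{(i+1)R-1,(i+1)R\}$, we can apply Lemma \ref{local} $k-1$ times without leaving this annulus, and $A\phi=0$ on all the boxes used. Hence $|\phi(z)|\le\kappa^{k-1}\Phi_i$ for such $z$. Let $\chi$ be the indicator function of $\{|z-y|\ge(i+1)R\}$. Since $\chi A\phi=0$,
\[ A(\chi\phi)(z)=\sum_{z'\in\Lambda,\ z'\sim z}(\chi(z)-\chi(z'))\phi(z'), \]
and this involves only the values of $\phi$ just estimated. Therefore
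\[ \Phi_{i+1}\le\|A^{-1}\|\,\|A(\chi\phi)\|\le2d|\Lambda|e^{\sqrt L}\kappa^{k-1}\Phi_i\le e^{-m'R}\Phi_i. \]
The last step uses $\kappa^k=e^{-m'R}e^{-k\ell^{9/10}}$ and $\kappa^{-1}\le e^\ell$.

For $x\in\Lambda$, at least $|x-y|/R-2n-2$ of the indices $1\le i<\lfloor|x-y|/R\rfloor$ are clear. As $m'\le1$, we get
\[ |\phi(x)|\le\exp\big(\sqrt L+(2n+2)R-m'|x-y|\big). \]
Finally $(2n+2)R\le8\ell^{d+3}L^{3/4}\le8L^{79/100}$, so $\sqrt L+(2n+2)R\le L^{9/10}$.
\end{proof}

\section{Multiscale analysis}\label{msasec}
The base case is a simple Lifshitz tail bound; compare \cite{Kir08}.

\begin{lem}\label{initial}
Let $\Lambda$ be an $L$-box with $L$ large. With probability at least $1-e^{-L^\theta}$, it is $(E,2L^{-1/20})$-regular for every $E\in[0,L^{-1/20}]$.
\end{lem}
\begin{proof}
Let $r=\lceil L^{1/50}\rceil$. Cut $\Lambda$ into segments parallel to $e_1$, each having between $r$ and $2r$ sites. By \eqref{anti} with $v=0$, outside an event of probability at most $(2L)^d(1-\rho)^r\le e^{-L^\theta}$, every segment $Q$ contains a site $z$ with $V_z\ge\sigma/2$. For real $\psi$ and $x\in Q$, Cauchy--Schwarz gives
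\[ \psi(x)^2\le\frac4\sigma V_z\psi(z)^2+4r\sum_{u,\,u+e_1\in Q}(\psi(u+e_1)-\psi(u))^2. \]
Summing over $x$ and $Q$ yields $\|\psi\|^2\le Cr^2\langle\psi,H_\Lambda\psi\rangle$.

So for $0\le E\le L^{-1/20}$, the spectrum of $H_\Lambda-E$ lies in $[\lambda,b]$ with $\lambda=cL^{-1/25}$. The matrix $W=1-(H_\Lambda-E)/b$ has norm at most $1-\lambda/b$, and $W^k(x,y)=0$ for $k<|x-y|$. From $(H_\Lambda-E)^{-1}=b^{-1}\sum_{k\ge0}W^k$ we get
\[ |(H_\Lambda-E)^{-1}(x,y)|\le\lambda^{-1}e^{-\lambda|x-y|/b}. \]
For large $L$ we have $\lambda^{-1}\le e^{L^{9/10}}$ and $\lambda/b\ge2L^{-1/20}$.
\end{proof}

Given $E_0\in(0,1]$, let $\mathsf P(L,m)$ be the statement that any two disjoint $L$-boxes satisfy
\[ \P[\text{for some $E\in[0,E_0]$, both boxes are $(E,m)$-singular}]\le e^{-L^\theta}. \]

\begin{lem}\label{step}
Let $E_0\in(0,1]$. Suppose that $\ell=\lfloor L^\theta\rfloor$ is large, that $\ell^{-1/20}\le m\le1$, and that $\mathsf P(\ell,m)$ holds. Then, with $m'=m-3\ell^{-1/10}$:
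\begin{enumerate}[label=(\Alph*)]
\item\label{onebox} for each $E\in[0,E_0]$, every $L$-box is $(E,m')$-regular with probability at least $1-e^{-L^\theta}$;
\item\label{twobox} $\mathsf P(L,m')$ holds.
\end{enumerate}
\end{lem}
\begin{proof}
For an $L$-box $\Lambda$, let $\mathcal B(\Lambda)$ be the event that for some $E\in[0,E_0]$ there are more than $n=\ell^{d+2}$ bad sites. On this event we can greedily choose $4\ell\le n/(4\ell)^d$ bad sites at mutual distances at least $2\ell$. Their boxes $B_x$ are disjoint, and we group them into $2\ell$ pairs. By independence, $\mathsf P(\ell,m)$ and \eqref{sizes},
\[ \P[\mathcal B(\Lambda)]\le\big(|\Lambda|^2e^{-\ell^\theta}\big)^{2\ell}\le e^{-2\ell}. \]
By Lemmas \ref{det} and \ref{wegner}, $\Lambda$ is $(E,m')$-singular with probability at most $2e^{-2\ell}\le e^{-L^\theta}$. This is \ref{onebox}.

For \ref{twobox}, suppose that disjoint $L$-boxes $\Lambda$ and $\Lambda'$ are both $(E,m')$-singular for some $E\in[0,E_0]$, and that neither $\mathcal B(\Lambda)$ nor $\mathcal B(\Lambda')$ occurs. By Lemma \ref{det}, both $H_\Lambda$ and $H_{\Lambda'}$ have an eigenvalue within $e^{-\sqrt L}$ of $E$. Let $\tilde E$ be the point of $[0,E_0]$ nearest to this eigenvalue of $H_\Lambda$. Then $\dist(\tilde E,\spec H_{\Lambda'})\le2e^{-\sqrt L}$, and $\Lambda'$ has at most $n$ bad sites at energy $\tilde E$. Once the potential on $\Lambda$ is fixed, there are at most $(2L)^d$ candidates for $\tilde E$. Applying Lemma \ref{wegner} in $\Lambda'$ to each of them, we find that the probability in $\mathsf P(L,m')$ is at most
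\[ \big(2+(2L)^d\big)e^{-2\ell}\le e^{-\ell-1}\le e^{-L^\theta}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}]
Fix a large $L_0$, so that Lemma \ref{initial} applies for $L\ge L_0$ and Lemma \ref{step} for $\ell\ge L_0$. Put $L_*=L_0^{100d}$ and $E_0=m_*=L_*^{-1/20}$. Given $L\ge L_*$, iterate the map $L\mapsto\lfloor L^\theta\rfloor$ until the result is below $L_*$. This produces scales
\[ \ell_0<\ell_1<\dots<\ell_k=L,\qquad\ell_i=\lfloor\ell_{i+1}^\theta\rfloor,\qquad L_0\le\ell_0<L_*,\qquad k\ge1. \]
Set $m_0=2\ell_0^{-1/20}\le1$ and $m_{i+1}=m_i-3\ell_i^{-1/10}$. Since $\sum_i3\ell_i^{-1/10}\le6\ell_0^{-1/10}\le\ell_0^{-1/20}$, we have
\[ m_i\ge\ell_0^{-1/20}\ge\max\{\ell_i^{-1/20},m_*\}\quad\text{for all }i. \]
Lemma \ref{initial} gives $\mathsf P(\ell_0,m_0)$, and Lemma \ref{step} then gives $\mathsf P(\ell_i,m_i)$ for each $i$ in turn. At the last step, part \ref{onebox} of that lemma proves the theorem, and part \ref{twobox} shows that
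\begin{equation}\label{allscales}
\mathsf P(L,m_*)\text{ holds for every }L\ge L_*.\qedhere
\end{equation}
\end{proof}

\section{Localization from the resolvent bounds}\label{locsec}
The passage from \eqref{allscales} to Theorem \ref{main} follows \cite{vDK89} for the spectral statement and is a lattice form of the argument of \cite{GK01} for the dynamical one. We use Schnol's theorem in the following form \cite[Section 7.1]{Kir08}: if $V$ is bounded, then for almost every $E$ with respect to the spectral measure of $H$, the equation $H\psi=E\psi$ has a non-zero polynomially bounded solution.

\begin{proof}[Proof of Theorem \ref{main}]
Let $I=[0,E_0]$. For distant sites $x,y\in\Z^d$, put $\ell=\lfloor|x-y|/2\rfloor$. With $\Lambda=\Z^d$, the $\ell$-boxes $B_x$ and $B_y$ are disjoint. Let $\Omega_{x,y}$ be the event that for every $E\in I$ at least one of them is $(E,m_*)$-regular. By \eqref{allscales} it has probability at least $1-e^{-\ell^\theta}$. On $\Omega_{x,y}$, Lemma \ref{local} shows that every solution of $H\psi=E\psi$ with $E\in I$ satisfies
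\begin{equation}\label{either}
|\psi(z)|\le e^{-m_*\ell/2}\max_{|u-z|\le\ell}|\psi(u)|\qquad\text{for $z=x$ or for $z=y$.}
\end{equation}

By Borel--Cantelli, almost surely, for each $x$ the event $\Omega_{x,y}$ holds for all but finitely many $y$. Let $\psi$ be a polynomially bounded solution with $E\in I$ and $\psi(x)\ne0$. When $|y|$ is large, the inequality in \eqref{either} fails for $z=x$, so it holds for $z=y$. Hence $\psi$ decays exponentially. By Schnol's theorem, the spectral measure on $I$ is carried by the countable set of eigenvalues. This proves (A).

For (B), let $(\psi_k)$ be an orthonormal basis of eigenfunctions for the range of $\chi_I(H)$. By Cauchy--Schwarz and Bessel's inequality, $\sum_k|\psi_k(u)\psi_k(v)|\le1$ for all $u,v$. Hence
\[ K(y):=\sup_{t\in\R}|\langle\delta_y,e^{-itH}\chi_I(H)\delta_0\rangle|\le\sum_k|\psi_k(0)\psi_k(y)|\le1. \]
On $\Omega_{0,y}$ we apply \eqref{either} to each $\psi_k$ and bound the maximum by a sum. This gives $K(y)\le2(2\ell+1)^de^{-m_*\ell/2}$. So for all $s\ge1$ and all $y$,
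\[ \E K(y)^s\le\E K(y)\le Ce^{-c|y|^\theta}. \]
Finally,
\[ \sup_{t\in\R}\big\|\langle X\rangle^{s_1}e^{-itH}\chi_I(H)\delta_0\big\|\le\sum_{y\in\Z^d}(1+|y|^2)^{s_1/2}K(y). \]
By Minkowski's inequality, the right side has a finite moment of every order $s\ge1$, and hence of every order $s_2>0$.
\end{proof}

\end{document}
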